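\documentclass[pre,onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Power-law roughening of the two-dimensional Kardar-Parisi-Zhang equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of Kardar-Parisi-Zhang growth in $2+1$ dimensions give a growth
exponent $\beta\approx0.24$ and a roughness exponent $\alpha\approx0.39$, but
rigorous theory has not excluded $\alpha=\beta=0$. We prove that both
exponents are positive. For the continuum equation with a short-distance
cutoff in the noise, and any nonzero coupling, the interface width is at least
$t^\delta$ at all large times. The root-mean-square height difference over a
large distance $r$ is at least $\min(r,t)^\delta$. The number $\delta>0$
depends neither on the coupling nor on the cutoff. The proof shows that the
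associated directed polymer visits atypical places on many time scales at
once. It does not determine the values of the exponents.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The equation of Kardar, Parisi and Zhang (KPZ) \cite{KPZ},
\begin{equation}\label{kpz}
\partial_t h(x,t)=\sigma_2\nabla^2h(x,t)+\lambda(\nabla h(x,t))^2+\eta(x,t),
\end{equation}
is the basic model of a randomly growing surface, and it also governs the free
energy of a directed polymer in a random medium. Here $\sigma_2>0$ is the
surface tension, $\lambda$ measures the nonlinearity and $\eta$ is a centered
Gaussian noise. Over a one-dimensional substrate the exponents and the height
distribution are known rigorously \cite{BQS,ACQ}.

Over a two-dimensional substrate the best information is numerical. Kelling
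and \'Odor \cite{KO} simulated the octahedron model on up to
$2^{17}\times2^{17}$ sites. They found $\beta=0.2415(15)$ and
$\alpha=0.393(4)$, against the proposal $\beta=1/4$ \cite{Lassig}. Later
simulations reduced the errors \cite{PP,KOG}, giving for example
$\alpha=0.3869(4)$ \cite{PP}. The analytical predictions rest on truncations
or on scaling hypotheses \cite{KCW,Oliveira,LGO}.

Much less has been proved. The limit theorems for the two-dimensional equation
require a coupling that vanishes as the scale grows \cite{CSZ,Critical}. At
fixed coupling the lattice polymer is known to be strongly disordered
\cite{Lacoin,BN}, but strong disorder alone does not force large fluctuations,
as polymers on trees show. The upper bound $\beta<1/2$ was obtained recently
for rotationally invariant first-passage percolation \cite{BSS,AB}. For lower
bounds the classical tool is the inequality $2\beta\ge1-d/z$ of Wehr and
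Aizenman \cite{WA} and Newman and Piza \cite{NP}, where $d$ is the substrate
dimension and $z$ the dynamical exponent. Together with $2/z=1+\beta$
\cite{Chatterjee} it yields only $\beta\ge0$ in $d=2$. A recent survey
accordingly lists $\alpha\ge0$ as the rigorous lower bound \cite{LGO}.

We consider Eq.~(\ref{kpz}) on $\mathbb R^2$ with $h(x,0)=0$. In two
dimensions the noise needs a cutoff, and we take
\begin{equation}
\eta(x,t)=\int\phi(x-y)\,\xi(y,t)\,dy ,
\end{equation}
where $\xi$ is space-time white noise and $\phi\ge0$ is smooth, compactly
supported and not identically zero. Writing $\E$ for the noise average, we
define the width of the infinite system and the height difference by
\begin{equation}
W^2(t)=\Var h(0,t),\qquad w^2(x,t)=\E\,[h(x,t)-h(0,t)]^2 .
\end{equation}
Family-Vicsek scaling \cite{FV} asserts that $W\sim t^\beta$, and that
$w\sim|x|^\alpha$ in the saturated regime $t\gg|x|^z$. Without assuming any
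scaling we prove the following.

\medskip\noindent
{\bf Theorem.} {\em There is an absolute constant $\delta>0$ such that, for
every $\sigma_2>0$, $\lambda\ne0$ and $\phi$ as above,
\begin{equation}\label{main}
W(t)\ge t^{\delta},\qquad w(x,t)\ge\min(|x|,t)^{\delta}
\end{equation}
whenever $t$ and $|x|$ exceed a threshold depending only on $\sigma_2$,
$\lambda$ and $\phi$.}
\medskip

The classical inequality allows the polymer to pass anywhere in the region
over which it wanders. However, a long polymer passes through points whose
onward free energy is above the typical value. These points can be recognized
from the later noise alone. Such tests on disjoint time intervals are
independent, so their gains multiply. We show that if the height scale grew
too slowly, the tests would gain a power of $t$ in the variance, which is a
contradiction. Section~\ref{sec:tools} sets up the tools and
Sec.~\ref{sec:scaling} proves (\ref{main}). One estimate on the height
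distribution is deferred to Sec.~\ref{sec:dist}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fractional moments of the directed polymer}\label{sec:tools}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By rescaling $t$ and $h$, and changing the sign of $h$ if necessary, we set
$\sigma_2=\lambda=1/2$. Let $D=\int\phi^2$, and let $\phi$ vanish for
$|x|>r_\phi$. The spatial covariance $R$ of the noise satisfies $0\le R\le D$
and vanishes beyond $2r_\phi$. The height scales $a$, $a'$, $b$, $b_j$ below
are always at least
\[
a_0=\max(16,D,r_\phi^2).
\]
Positive constants $c,C$ are absolute, while $c_\phi,C_\phi$ may depend on
$\phi$. Thresholds for ``large'' times and indices may also depend on $\phi$.
We write $[X]_\pm=\max(\pm X,0)$.

With $p_t$ the heat kernel of planar Brownian motion $B$, define
\begin{equation}
Z_{s,t}(x,y)=p_{t-s}(y-x)\,\mathrm E_{x\to y}
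\exp\Big[\int_s^t\eta(B_u,u)\,du-v(t-s)\Big],
\end{equation}
where the average is over Brownian bridges. Put
$Z_{s,t}(x)=\int Z_{s,t}(x,y)\,dy$, and
$Z_t(\nu)=\int Z_{0,t}(x)\,\nu(dx)$ for a probability measure $\nu$. By the
Feynman-Kac formula and time reversal, the field $h(\cdot,t)-vt$ has the law
of $\ln Z_{0,t}(\cdot)$. Jensen's inequality shows that $\E h(0,t)$ is
superadditive and lies in $[0,Dt/2]$, and we choose
$v=\lim_t\E h(0,t)/t=\sup_t\E h(0,t)/t$. The free energies and their mean lags
are
\begin{equation}
F_t=\ln Z_{0,t}(0),\quad \hat F_t=\ln Z_{0,t}(0,0),\qquad
g(t)=-\E F_t,\quad G(t)=-\E\hat F_t .
\end{equation}
Both lags are continuous for $t>0$. Moreover $0\le g(t)\le Dt/2$ and
$g(t)=o(t)$. We write $g^*(t)=\max_{u\le t}g(u)$.

\medskip\noindent{\em Galilean symmetry.}
Let $q(u)$ be a deterministic, piecewise constant velocity. Inserting
$\exp(\int q\cdot dB-\frac12\int|q|^2du)$ into the path average is equivalent
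to replacing $\xi(x,u)$ by $\xi(x+\int_0^uq,u)$, which has the same law. A
superscript $q$ marks this operation. Similarly, $Z_{0,t}(x,y)$ has the law of
$e^{-|x-y|^2/2t}Z_{0,t}(0,0)$.

It follows that for a function $f\ge0$ independent of the noise in $[0,s]$,
\begin{equation}\label{glue}
\ln\int Z_{0,s}(0,x)f(x)\,dx\ge\ln\int e^{-|x|^2/2s}f(x)\,dx+\Theta,
\qquad \E(\Theta\mid f)=-G(s),\quad \E([\Theta]_-\mid f)\le\E[\hat F_s]_- .
\end{equation}
This is Jensen's inequality, with $\Theta$ the average of
$\ln Z_{0,s}(0,x)+|x|^2/2s$ over the density proportional to
$e^{-|x|^2/2s}f(x)$. The same bound applies at the final end of a polymer.
Taking $f=1$ gives $G(s)\ge g(s)$ for $s\ge2$.

\medskip\noindent{\em Gaussian convexity.}
We use Theorem 1 of Chen \cite{Chen}: if $X$ is a convex function of a finite
Gaussian vector and $\E e^{\theta X}<\infty$ for all $\theta>0$, then
\[
\Lambda_X(\theta)=\theta^{-1}\ln\E e^{\theta X},\qquad\Lambda_X(0)=\E X,
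\]
is convex in $\theta$. The conclusion extends to $F_t$ and $\hat F_t$. Indeed,
their conditional expectations given finitely many coordinates of $\xi$ are
convex functions, and converge together with all exponential moments.

\medskip\noindent{\em Time scales.}
For $0<\theta\le1$, concavity gives $\E Z_t(\nu)^\theta\ge\E e^{\theta F_t}$.
Hence $\ln\E e^{\theta F_t}$ is superadditive in $t$, and we can define
\begin{equation}
\gamma(\theta)=\lim_{t\to\infty}\frac{\ln\E e^{\theta F_t}}t
=\sup_t\frac{\ln\E e^{\theta F_t}}t\ge0,
\qquad \tau(a)=\frac1{\gamma(1/a)}\in(0,\infty].
\end{equation}
One may think of $\tau(a)$ as the time needed to build fluctuations of size
$a$. Convexity gives $\gamma(\theta/k)\le\gamma(\theta)/k^2$ for $k\ge1$, and
$\gamma(1)\le D/2$. Thus
\begin{equation}\label{tau}
\E e^{F_t/a}\le e^{t/\tau(a)},\qquad \tau(ka)\ge k^2\tau(a),\qquad
\tau(a)\ge2a^2/D\ge32 .
\end{equation}
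For $t\le\tau(a)$ we obtain
\begin{gather}
\E[F_t]_+\le a,\qquad \E[\ln Z_t(\nu)]_-\le\E[F_t]_-\le a+g(t),\label{parts}\\
\E e^{F_t/2a}\le e^{(a-g(t))/4a},\qquad \Var F_t\le2a\,(a+g(t)).\label{conv}
\end{gather}
The first line uses $[X]_+\le e^{X-1}$ and Jensen's inequality. The second
uses the convexity of $\Lambda=\Lambda_{F_t}$, with $\Lambda(0)=-g(t)$,
$\Lambda'(0)=\frac12\Var F_t$ and $\Lambda(1/a)\le a$.

Over a unit time interval, $\E Z_{s,s+1}(x,y)\le e^{D/2}p_1(y-x)\le e^{D/2}$.
Averaging first over the last unit interval and using concavity, we get for
all $\nu$ and $t\ge2$
\begin{equation}\label{ptp}
\E\Big[\int Z_{0,t}(0,y)\,\nu(dy)\Big]^{1/a}\le e^{1+t/\tau(a)} .
\end{equation}
In particular $\E[\hat F_t]_-\le G(t)+3a$ for $2\le t\le\tau(a)$.

\medskip\noindent{\em Coarse graining.}
Fix $a$ and $s\ge2$. Tile the plane by squares $\Box_z$ of side $r=\sqrt{as}$
centered at $rz$, $z\in\mathbb Z^2$. Let $Z_t(\nu,\Box_z)$ be the part of
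$Z_t(\nu)$ due to paths ending in $\Box_z$. As in \cite{CV,Lacoin}, we cut a
long polymer at multiples of $t$ and use
$(\sum y_i)^{1/a}\le\sum y_i^{1/a}$. This gives
\begin{equation}\label{coarse}
e^{t/\tau(a)}\le\sup_{\nu\text{ on }\Box_0}\ \sum_z\E Z_t(\nu,\Box_z)^{1/a}.
\end{equation}
For $x'\in\Box_0$ we have $|x|^2/2s\le|x-x'|^2/2+a/2$. Therefore every $\nu$
on $\Box_0$ satisfies
\begin{equation}\label{smooth}
\E\int\nu(dx')\,Z_{0,1}(x',x)\le e^{a}\,e^{-|x|^2/2s}.
\end{equation}
Also, the indicator of $\Box_z$ is at most $e^{a}e^{-|y-rz|^2/2s}$. Let
$t>2s$. Using these two facts, and then (\ref{glue}) at both ends,
\begin{align*}
\E Z_{t-2s+1}(\nu,\Box_z)^{1/a}
&\le C\,\E\Big[\iint e^{-|x|^2/2s}Z_{s,t-s}(x,y)\,e^{-|y-rz|^2/2s}dx\,dy\Big]^{1/a}\\
&\le Ce^{2G(s)/a}\,\E Z_{0,t}(0,rz)^{1/a}
=Ce^{2G(s)/a}\,e^{-s|z|^2/2t}\,\E e^{\hat F_t/a}.
\end{align*}
Summing over $z$ in (\ref{coarse}) yields
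\begin{equation}\label{lower}
\ln\E e^{\hat F_t/a}\ge\frac{t-2s}{\tau(a)}-\frac{2G(s)}a-\ln\frac ts-C .
\end{equation}
For $\Lambda=\Lambda_{\hat F_t}$, convexity gives
$-G(t)\ge2\Lambda(1/2a)-\Lambda(1/a)$. We bound the first term by
(\ref{lower}), with $2a$ in place of $a$, and the second by (\ref{ptp}):
\begin{equation}\label{rec}
G(t)\le4G(s)+Ca\ln(t/s),\qquad 4\le2s<t\le\tau(a).
\end{equation}
The choice $s=2$, together with (\ref{tau}), shows that
\begin{equation}\label{crude}
g(t)\le C_\phi\,a\ln t\quad(4<t\le\tau(a)),\qquad
g(t)\le C_\phi\sqrt t\,\ln t\quad(t>4).
\end{equation}

To remove the logarithm we iterate (\ref{rec}). Put $a_l=16^la_0$ and
$\tau_l=\tau(a_l)$. Given finite times $4\le t_0\le t_1\le\dots$ with
$t_l\le\tau_l$, define
\[
G_l=\max_{2\le t\le t_l}G(t),\qquad m_0=\frac{G_0}{a_0},\qquad
m_l=\ln\frac{t_l}{t_{l-1}}\ \ (l\ge1),\qquad
M_l=\sum_{j=0}^l4^{j-l}(m_j+1).
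\]
Equation (\ref{rec}) with $s=t_{l-1}/2$ gives
$G_l\le4G_{l-1}+Ca_l(m_l+1)$. Hence
\begin{equation}\label{ladder}
G_l\le Ca_lM_l,\qquad \sum_{l=0}^NM_l\le\tfrac43\,(\ln t_N+m_0+N+1).
\end{equation}

We also need a bound in the opposite direction, which says that slow growth of
the height scale forces a large lag. There is an absolute constant $C_0$ such
that, for $a\le a'$ and any finite $t'=e^n\tau(a)\le\tau(a')$,
\begin{equation}\label{lag}
n\ge C_0\Big[1+\frac{G(\tau(a))}a\Big]\quad\Longrightarrow\quad
g^*(t')+a'\ge\frac{an}{100}.
\end{equation}
This is proved in Sec.~\ref{sec:dist}, using only the present section.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Surface growth scaling}\label{sec:scaling}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a time $T$. The polymer measure $\mu$ is Wiener measure from the origin,
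reweighted by $e^{\mathcal E}$ with $\mathcal E=\int_0^T\eta(B_u,u)\,du$. For
fixed noise it is Markovian, and after time $T$ the path is a free Brownian
motion. Let $Y_s=B_s-U$, where $U$ is independent and has density
$\phi/\|\phi\|_1$. Brackets $\langle\cdot\rangle$ denote the joint average
over the noise, the path and $U$.

Let $\mathcal G_s$ be generated by the noise after time $s$, and let $\rho_s$
be the conditional density of $Y_s$ given $\mathcal G_s$. The derivative of
$F_T$ with respect to $\xi(y,s)$ is $\mu[\phi(B_s-y)]$. The Clark-Ocone
formula, applied to KPZ as in \cite{DGK}, therefore reads
\begin{equation}\label{CO}
V_T(s):=\E\Var(F_T\mid\mathcal G_s)
=\|\phi\|_1^2\int_0^{\min(s,T)}du\ \E\int\rho_u(y)^2dy .
\end{equation}
Thus $V_T$ is nondecreasing, $V_T(s)\le Ds$, and $V_T(T)=W^2(T)$.

Let $\psi(y)>0$ be a $\mathcal G_s$-measurable field with $\E\psi(y)\le1$ for
every $y$. For any deterministic probability density $\chi$, Jensen's
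inequality gives $\langle\ln(\chi\psi/\rho_s)(Y_s)\rangle\le0$ and
$\ln\E\int\rho_s^2\ge\langle\ln\rho_s(Y_s)\rangle$. With $\chi$ the centered
isotropic Gaussian of second moment $\langle|Y_s|^2\rangle$, we get
\begin{equation}\label{entropy}
\ln\E\int\rho_s^2\ \ge\ \langle\ln\psi(Y_s)\rangle
-\ln\big(e\pi\langle|Y_s|^2\rangle\big).
\end{equation}
The choice $\psi=1$ is the classical bound.

\medskip\noindent{\em Displacements.}
Let $\Delta_1,\dots,\Delta_n$ be the increments of $B$ over nonoverlapping
subintervals of $[0,T]$, each of length $\ell$. For every $b$,
\begin{equation}\label{disp}
\sum_i\langle|\Delta_i|^2\rangle\le4\ell\,\big[3bn+bT/\tau(b)+g(T)\big].
\end{equation}
To see this, note that $|x|^2/4\ell\le b/2+\max_q(q\cdot x-\ell|q|^2)$, where
$q$ runs over $\sqrt{b/\ell}\,\mathbb Z^2$. Therefore
\[
e^{F_T}\,\mu\big[e^{\sum_i|\Delta_i|^2/4\ell}\big]
\le e^{nb/2}\sum_{q_1,\dots,q_n}e^{-\ell\sum_i|q_i|^2/2}\,e^{F_T^q},
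\]
where $q(u)$ equals $q_i$ on the $i$th interval and vanishes elsewhere. The
power $1/b$ of the right side has mean at most
$e^{n/2}(\sum_ze^{-|z|^2/2})^ne^{T/\tau(b)}\le e^{3n+T/\tau(b)}$. Jensen's
inequality now gives (\ref{disp}).

If $T\le\tau(a)$, the case $n=1$ shows that
$\langle|Y_s|^2\rangle\le C(1+s)(a+g(T))$ for $s\le T$. Inserting this into
(\ref{CO}) and (\ref{entropy}) with $\psi=1$, and comparing with (\ref{conv}),
we find
\begin{equation}\label{logbound}
a\,(a+g(T))^2\ge c_\phi\ln T,\qquad T\le\tau(a).
\end{equation}

\medskip\noindent{\em A test on many scales.}
Let $T\le\tau(a)$ be large. Take times
$2\le u_0\le\dots\le u_J\le T^{1/4}$ and heights $b_1,\dots,b_J$ with
$u_j\le\tau(b_j)$. We claim that
\begin{equation}\label{key}
\Sigma:=\sum_{j=1}^J\Big[\frac{g(u_j)-2G(u_{j-1})}{4b_j}-C\Big]
\le3\ln a+2\ln\ln T+C_\phi .
\end{equation}
Terms with $u_j=u_{j-1}$ are negative and can be left out. For the other terms,
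and for $0\le s\le T':=T-T^{1/4}$, define
\begin{align*}
S_j(y)&=\ln\int e^{-|x-y|^2/2u_{j-1}}\,Z_{s+u_{j-1},\,s+u_j}(x)\,dx,\\
\psi(y)&=\prod_j\exp\frac{2S_j(y)+g(u_j)-2G(u_{j-1})-b_j}{4b_j}.
\end{align*}
The factors depend on disjoint time intervals after $s$, so they are
independent and $\mathcal G_s$-measurable. By (\ref{glue}),
$\E e^{S_j/2b_j}\le e^{G(u_{j-1})/2b_j}\,\E e^{F_{u_j}/2b_j}$. Hence
(\ref{conv}) shows that each factor has mean at most one, and $\psi$ is
admissible in (\ref{entropy}).

Let an overline denote the uniform average over $s\in[0,T']$. The main step is
to show that $S_j$ has almost no lag at the position of the polymer:
\begin{equation}\label{thick}
\overline{\langle S_j(Y_s)\rangle}\ge-Cb_j .
\end{equation}
Write $\ell=u_{j-1}$, $\ell'=u_j-u_{j-1}$ and $u=s+\ell$. Let $\kappa$ be the
density of $B_u$ given $B_{u-1}$ under $\mu$. Since $u-1>s$, further
conditioning on $Y_s$ does not change it. Jensen's inequality with respect to
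$\kappa$ gives
\begin{equation}\label{three}
\langle S_j(Y_s)\rangle\ge\langle\ln Z_{u,u+\ell'}(B_u)\rangle
-\frac{\langle|B_u-Y_s|^2\rangle}{2\ell}-\langle\ln\kappa(B_u)\rangle .
\end{equation}
We treat the terms from right to left. In each case we sum over an arithmetic
progression of values of $s$, and then integrate over its offset.

The relative entropy of $\mu$ with respect to Wiener measure is at most
$\ln\mathrm Ee^{2\mathcal E}-2\ln\mathrm Ee^{\mathcal E}$, where $\mathrm E$
is the Wiener average. Its mean is therefore at most $2DT$. Since $p_1\le1$,
the quantity $\langle\ln\kappa(B_u)\rangle$ is bounded by the mean relative
entropy of the step from $u-1$ to $u$. By the chain rule these entropies sum
to at most $2DT$ along a progression of step one. Thus
$\overline{\langle\ln\kappa(B_u)\rangle}\le2DT/T'\le4b_j$.

For the middle term we use a progression of step $\ell\le\tau(b_j)$. By
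(\ref{disp}) and (\ref{crude}),
\[
\overline{\langle|B_{s+\ell}-B_s|^2\rangle}
\le8\ell\,[4b_j+\ell g(T)/T]\le40\,\ell\,b_j .
\]
As $|U|^2\le a_0$, the middle term also costs at most $Cb_j$.

For the first term, let $0=s_0<\dots<s_n=T$ be any partition. The Markov
property of Brownian motion gives
$\mu[\prod_iZ_{s_i,s_{i+1}}(B_{s_i})^{-1}]=e^{-F_T}$, so
\begin{equation}\label{partition}
\sum_i\langle\ln Z_{s_i,s_{i+1}}(B_{s_i})\rangle\ge-g(T).
\end{equation}
We apply this to the intervals $[u,u+\ell']$ of a progression of step $\ell'$,
completed by one initial and one final interval. The initial interval
contributes $-g(s_1)\le0$. The final one has length at most $T^{1/4}$. If the
path were Brownian and independent of the noise, its term $X$ would obey
$\E\,\mathrm Ee^{kX}\le\exp(k^2DT^{1/4}/2)$ for $k\ge1$. The true joint law
has relative entropy at most $2DT$ with respect to that product law. The
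entropy inequality with $k=T^{3/8}$ then gives
\[
\langle X\rangle\le k^{-1}\big(2DT+k^2DT^{1/4}/2\big)\le3DT^{5/8}.
\]
So the first term of (\ref{three}) has average at least
$-(\ell'/T')[g(T)+3DT^{5/8}]\ge-1$ for large $T$. This proves (\ref{thick}).

We now average (\ref{entropy}) over $s$ and use Jensen's inequality in
(\ref{CO}). The length $T'$ of the time integral cancels the factor $T$ in
$\langle|Y_s|^2\rangle\le CT(a+g(T))$. This cancellation is where $d=2$
matters. The result is
\[
\Var F_T\ge\frac{c_\phi\,e^{\Sigma}}{a+g(T)} .
\]
By (\ref{conv}) and (\ref{crude}), $e^\Sigma\le C_\phi a^3\ln^2T$, which is
(\ref{key}).

\medskip\noindent{\em Growth of the time scales.}
First, $\tau(a)$ is finite for every $a$. Otherwise (\ref{logbound}) would
make $g(t)$ grow at least like $\sqrt{\ln t}$. This contradicts (\ref{key})
with $J=1$, $u_0=2$, $u_1=T^{1/4}$ and $b_1=a$, as $T\to\infty$.

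Next take $T=\tau_N$ with $N$ large, and put $t_l=\min(\tau_l,T^{1/4})$ for
all $l\ge0$. By (\ref{ladder}) and (\ref{lag}) there is an absolute $C_1$ such
that
\begin{equation}\label{lag2}
g^*(t_l)+a_l\ge\frac{a_k}{100}\Big[\ln\frac{t_l}{t_k}-C_1M_k\Big],
\qquad k<l .
\end{equation}
Indeed, if the bracket is positive then $t_k=\tau_k$ and (\ref{lag}) applies.

Let $u(l)$ be the last point of $[2,t_l]$ at which $g$ is maximal. It is
nondecreasing in $l$, and $g(u(l))\ge g^*(t_l)-a_0$. Fix integers
$P\ge H\ge1$, to be chosen as absolute constants. For each $i=0,\dots,P-1$
apply (\ref{key}) with $a=a_N$, $u_j=u(i+jP)$ and $b_j=a_{i+jP}$, using all
indices $i+jP\le N+H$. Adding the results and inserting (\ref{ladder}) and
(\ref{lag2}) gives
\begin{equation}\label{sum}
\sum_{l=P}^{N+H}\Big\{\frac{16^{-H}}{400}
\Big[\ln\frac{t_l}{t_{l-H}}-C_1M_{l-H}\Big]-C\,16^{-P}M_{l-P}-C\Big\}
\le P\,(3\ln a_N+2\ln\ln T+C_\phi).
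\end{equation}
The logarithms on the left telescope to at least
$\frac H4\ln T-H\ln\tau_P$. By (\ref{ladder}), each of the two sums of $M$'s
is at most $\frac13\ln T+2N+C_\phi$. We choose $H$ with $H/4-C_1/3\ge1$, and
then $P$ so large that the total coefficient of $\ln T$ on the left is
positive. Then $c\ln T\le CN+C\ln\ln T+C_\phi$, and therefore
\begin{equation}\label{poly}
\ln\tau_N\le C_2N\qquad\text{for all large }N,
\end{equation}
with $C_2$ absolute. In other words, $\tau(a)$ grows at most like a power of
$a$.

\medskip\noindent{\em The growth exponent.}
To pass from exponential moments to the variance, we use (\ref{ladder}) again,
now with $t_l=\tau_l$. By (\ref{poly}), for large $N$ there is a
$k\in[N/2,N]$ with $M_k\le C$. At this level
\[
G(\tau_k)\le Ca_k,\qquad\tau_k\le C\tau_{k-1}.
\]
Put $a=a_k$ and $t=K\tau_k$, where $K\ge100$ is a sufficiently large absolute
constant. For a probability measure $\nu$ on the disc $|y|^2\le at$, let
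$X=\ln\int Z_{0,t}(0,y)\,\nu(dy)$. Then
\[
\E e^{X/a}\ge e^{-1/2}\,\E e^{\hat F_t/a}\ge2e^{K/2},\qquad
\E e^{2X/a}\le e^{CK},\qquad \E e^{X/(\sqrt Ka)}\le e^2 .
\]
The first bound follows from concavity, Galilean symmetry and (\ref{lower})
with $s=\tau_k$. The other two follow from (\ref{ptp}), because
$\tau(a/2)\ge\tau_{k-1}$ and $\tau(\sqrt Ka)\ge t$. The Paley-Zygmund
inequality gives $\Prob(X\ge Ka/2)\ge c$, and Markov's inequality gives
$\Prob(X\le3\sqrt Ka)\ge1/2$. Two independent copies thus satisfy
$\Prob(X-X'\ge2a)\ge c_1$, with $c_1>0$ absolute.

Let $T\ge t$, and choose $\nu$ with density proportional to $Z_{t,T}(y)$ on
the disc. Up to a $\mathcal G_t$-measurable term, $F_T$ equals
$X-\ln\mu(|B_t|^2\le at)$. The correction to $X$ is nonnegative, and it
exceeds $\ln2$ with probability at most $2\langle|B_t|\rangle/\sqrt{at}$.
Resampling the noise in $[0,t]$ produces a copy $F_T'$ with
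\begin{equation}\label{resample}
2V_T(t)=\E(F_T-F_T')^2\ge
a^2\Big[c_1-\frac{2\langle|B_t|\rangle}{\sqrt{at}}\Big].
\end{equation}

It remains to bound $\langle|B_t|\rangle$ uniformly in $T$. Take the velocity
$q$ on $[0,s]$, $-q$ on $[s,2s]$ and zero afterwards. Then
\[
\ln\mu\big[e^{q\cdot(2B_s-B_{2s})}\big]=s|q|^2+F_T^q-F_T .
\]
This transformation leaves the noise after time $2s$ unchanged, so
$\E|F_T^q-F_T|\le2V_T(2s)^{1/2}$. Using both $q$ and $-q$, we get
\[
\langle|q\cdot(2B_s-B_{2s})|\rangle\le\ln2+s|q|^2+4V_T(2s)^{1/2}.
\]
We optimize over $|q|$ along each axis, and use the identity
$B_u=\sum_{i\ge0}2^{-i-1}(2B_{2^iu}-B_{2^{i+1}u})$. For every $u>0$ this gives
\[
\langle|B_u|\rangle\le C\sqrt u\sum_{i\ge0}2^{-i/2}
\big[1+V_T(2^{i+1}u)\big]^{1/4}.
\]
Inserting $V_T(s)\le Ds$ either in all terms, or only in those with
$2^{i+1}>u$, we obtain
\begin{equation}\label{wander}
\langle|B_u|\rangle\le C_\phi(1+u)^{3/4},\qquad
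\langle|B_t|\rangle\le\sqrt t\,\big[CV_T(t^2)^{1/4}+C_\phi\big].
\end{equation}

Suppose that $V_T(t^2)\le\epsilon a^2$. Then (\ref{resample}) and
(\ref{wander}) give $2\epsilon\ge c_1-C\epsilon^{1/4}-C_\phi a^{-1/2}$. This
is false for a small absolute $\epsilon$ once $N$ is large. Hence
$V_T(t^2)\ge ca^2\ge c\,16^N$. Given a large $s$, choose the largest $N$ with
$K^2e^{2C_2N}\le s$. Then $t^2\le s$ by (\ref{poly}), and
\begin{equation}\label{V}
V_T(s)\ge s^{5\delta}\quad\text{for all }T\ge s,\qquad \delta=\frac1{5C_2}.
\end{equation}
The case $s=T$ gives $W(T)\ge T^{5\delta/2}$.

\medskip\noindent{\em The roughness exponent.}
We apply the Clark-Ocone formula to $\ln Z_{0,T}(x)-\ln Z_{0,T}(0)$ and keep
only the times up to $s\le T$:
\[
w^2(x,T)\ge2V_T(s)-2\int_0^s\langle R(B_u-B_u')\rangle\,du .
\]
Here $B_u$ and $B_u'$ are the positions of polymers started at $0$ and $x$,
sampled independently given $\mathcal G_u$. For $|x|>6r_\phi$ the integrand
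vanishes unless one of them has moved at least $|x|/3$. By (\ref{wander}) and
Markov's inequality, the integral is at most $C_\phi s^{7/4}/|x|$ for $s\ge1$.
With $s=\min(T,|x|^{1/2})$ this error is negligible, and (\ref{V}) yields
\[
w(x,T)\ge\min(|x|,T)^{5\delta/4}.
\]
Both powers obtained exceed $\delta$, which absorbs the constants from the
initial rescaling. This proves (\ref{main}), once (\ref{lag}) is established.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Probability distributions}\label{sec:dist}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove (\ref{lag}) by studying the upper tail of the height. If the lag
stays small for a long time, upward excursions must be very rare. A renewal
argument then shows that they are too rare to produce the rate $1/\tau(a)$. In
the notation of (\ref{lag}), put
\[
b=g^*(t')+a',\qquad s=\tau(a),\qquad t=ns,\qquad
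Q=\lfloor e^n/(n+1)\rfloor ,
\]
so that $Q(t+s)\le t'$.

By (\ref{parts}), $\Prob(\ln Z_u(\nu)\ge-2b)\ge1/2$ for all $\nu$ and
$u\le t'$. Stopping the continuous process $\ln Z_u(\nu)$ when it first
reaches a level $y>0$, we get
\begin{equation}\label{levy}
\Prob\Big(\max_{u\le\ell}\ln Z_u(\nu)\ge y\Big)
\le2\,\Prob\big(\ln Z_\ell(\nu)\ge y-2b\big),\qquad \ell\le t'.
\end{equation}
Since $\E[F_{t'}]_+\le b$, it follows that
$\Prob(\max_{u\le t'}F_u\ge18b)\le1/8$.

\medskip\noindent{\em Repeated trials.}
We claim that
\begin{equation}\label{trials}
\Prob(F_\ell\ge22b+\ln Q)\le8/Q,\qquad \ell\le t'/Q .
\end{equation}
Suppose not. For any $\nu$, the $\nu$-measure of the set
$\{x:\ln Z_{0,\ell}(x)\ge22b+\ln Q\}$ then has mean above $8/Q$. It is
therefore at least $4/Q$ with probability at least $4/Q$, and in that case
$\ln Z_\ell(\nu)\ge22b$. We take for $\nu$ the endpoint distribution at time
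$i\ell$. Given the past, each increment $F_{(i+1)\ell}-F_{i\ell}$ is thus at
least $22b$ with probability at least $4/Q$.

Call an index $0\le i<Q$ good if $F_{i\ell}\ge-4b$. By (\ref{parts}), each
index is good with probability at least $3/4$. So with probability at least
$1/2$ there are at least $Q/2$ good indices. The probability that the first
$\lceil Q/2\rceil$ good indices exist, and that none is followed by an
increment of at least $22b$, is at most $(1-4/Q)^{Q/2}\le e^{-2}$. Hence
$\max_{u\le t'}F_u\ge18b$ with probability at least $1/2-e^{-2}>1/8$. This
contradiction proves (\ref{trials}).

\medskip\noindent{\em Starting from a square.}
Let $\nu$ be supported on the square $\Box_0$ of side $r=\sqrt{as}$. By
(\ref{smooth}) and Markov's inequality,
\[
\ln Z_t(\nu)\le S+a+\ln Q,\qquad S=\ln\int e^{-|x|^2/2s}Z_{1,t}(x)\,dx,
\]
except with probability $1/Q$. By (\ref{glue}) and the remark after
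(\ref{ptp}), for every $y'$,
\[
\Prob(S\ge y')\le2\,\Prob\big(F_{s+t-1}\ge y'-2G(s)-6a\big).
\]
Combining these bounds with (\ref{levy}) and (\ref{trials}), and using
$\ln Q\le n$, we find
\begin{equation}\label{tail}
\Prob\Big(\max_{u\le t}\ln Z_u(\nu)\ge y\Big)\le\frac{34}Q,\qquad
y=24b+2G(s)+7a+2n .
\end{equation}

\medskip\noindent{\em Renewal.}
Let $q$ run over the four constant velocities of size $\sqrt{a/t}$ along the
axes. For each $z$, one of them satisfies
$q\cdot(x'-x)\ge a(|z|_\infty-1)/\sqrt n$ for all $x\in\Box_0$ and
$x'\in\Box_z$. Since $|q|^2u\le a$ for $u\le t$, summation over $z$ gives
\begin{equation}\label{blocks}
\sum_zZ_u(\nu,\Box_z)^{1/a}\le Cn\,\max_qZ_u^q(\nu)^{1/a},\qquad u\le t .
\end{equation}
Let $A<\infty$ be the supremum of $\E Z_u(\nu)^{1/a}$ over $u\le t$ and $\nu$
on $\Box_0$. We stop when one of the four processes $Z^q_u(\nu)$ first reaches
$e^y$. By Galilean symmetry and (\ref{tail}), this happens by time $t$ with
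probability at most $136/Q$. Up to and including the stopping time, the left
side of (\ref{blocks}) is at most $Cne^{y/a}$. After it, the mass in each
square evolves in fresh noise and contributes a factor at most $A$ to the mean.
Therefore
\begin{equation}\label{renewal}
A\le Cne^{y/a}\,(1+136A/Q).
\end{equation}

Suppose that $b<an/100$. For large $C_0$, the hypothesis of (\ref{lag}) and
$a\ge16$ imply $y/a\le n/2$. As $Q$ is of order $e^n/n$ and $n\ge C_0$,
(\ref{renewal}) then gives $A\le Cne^{n/2}$. Finally, (\ref{coarse}) and
(\ref{blocks}) yield
\[
e^n=e^{t/\tau(a)}\le CnA\le Cn^2e^{n/2},
\]
which is impossible if $C_0$ is large enough. This proves (\ref{lag}) and
completes the proof of the theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions and discussion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

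We have proved that the $(2+1)$-dimensional KPZ surface roughens at least as a
power of time and of distance, however weak the nonlinearity. Thus
$\beta\ge\delta$ and $\alpha\ge\delta$, with the exponents understood as lower
limits. The bound on height differences is uniform in $t\ge|x|$, so it covers
the saturated regime. For the continuum equation this rules out an eventual
crossover to logarithmic or bounded roughness, which simulations such as
\cite{KO,PP,KOG} cannot do. To our knowledge it is the first power-law lower
bound for a model of this class with short-range noise above one substrate
dimension. If the relation $\alpha+z=2$ holds, it also gives $z<2$.

The closest earlier argument is that of \cite{WA,NP}, which corresponds to
$\psi=1$ in (\ref{entropy}). The fractional-moment coarse graining comes from
\cite{CV,Lacoin}. Gaussian convexity \cite{Chen} has recently been applied to
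moments of two-dimensional polymers \cite{LX} and to spin-glass fluctuations
\cite{AL}. Relations between the lag of the mean and the random fluctuations
were studied in \cite{AZ,ADH,Nakajima}. Bounding a selection bias by a
relative entropy is a standard device, see for example \cite{RZ}. The new
ingredients are the test (\ref{key}) and the matching bounds (\ref{ladder})
and (\ref{lag}) on the two lags. These bounds lose no logarithmic factor, and
this is what allows the gains from different scales to add up.

The result has definite limits. We have not evaluated $\delta$, and the proof
would give a value far below $0.24$. It does not sharpen the numerical
estimates, nor does it decide whether $\beta=1/4$. It also uses exact Galilean
symmetry, so it applies to the continuum equation and not directly to the
octahedron model of \cite{KO}. Carrying it over to a lattice model would
require control of the growth velocity and of the fractional moments as
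functions of the surface tilt.

\end{document}
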